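\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\U}{\mathbb{U}}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}
\title{Fourfold Massey products and formal Hilbert 90}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a profinite group. When $G$ is an absolute Galois group, Merkurjev and Scavia proved that every defined fourfold Massey product of classes in $H^1(G,\F)$ contains zero. They left open whether this follows from Hilbert's Theorem 90 alone. We prove that it does. It is even enough that, for one twist of $\Z/4\Z$, the mod $2$ characters of all open subgroups of index dividing $4$ lift to cocycles with values in that twist. Subgroups of index at most $2$ do not suffice. In particular, fourfold Massey vanishing modulo $2$ holds for all $1$-cyclotomic profinite groups, and for the \'etale fundamental groups of connected semilocal $\Z[1/2]$-schemes.
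\end{abstract}

\maketitle

\section{Introduction}

Throughout, $G$ is a profinite group and $H^i(G)$ is its continuous cohomology with coefficients in the trivial module $\F$. Cup products are written by juxtaposition. To $\chi_1,\dots,\chi_n\in H^1(G)$ one attaches a subset $\langle\chi_1,\dots,\chi_n\rangle\subseteq H^2(G)$, their $n$-fold Massey product. It is \emph{defined} if it is nonempty, and it \emph{vanishes} if it contains zero. The same construction is available modulo any prime $p$. Min\'a\v{c} and T\^an \cite{MT1} conjectured that, for absolute Galois groups and $n\geq 3$, defined Massey products vanish.

In \cite[Question 1.2]{MS3}, Merkurjev and Scavia ask whether this holds for every profinite group satisfying \emph{formal Hilbert 90}. Such groups are also called $1$-cyclotomic, and they include all absolute Galois groups. They single out the case $n=4$, $p=2$: there they have a proof for fields, but it uses algebraic geometry, and they do not know whether the result extends. Our purpose is to settle this case affirmatively. We do so in Theorem \ref{Main}, under the following hypothesis, which is a small part of formal Hilbert 90:
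\begin{quote}
there is $\e\in H^1(G)$ such that $\chi^2=\e\chi$ for every open subgroup $H$ of index dividing $4$ and every $\chi\in H^1(H)$.
\end{quote}
We make no claim about $n\geq5$ or about odd primes.

The earlier results that bear on the question are these.
\begin{enumerate}
\item Triple products vanish for absolute Galois groups. For $p=2$ this is due to Hopkins and Wickelgren \cite{HoW} over number fields, and to Min\'a\v{c} and T\^an \cite{MT1} in general. For all $p$ it is due to Matzri \cite{Ma}, Efrat and Matzri \cite{EM}, and Min\'a\v{c} and T\^an \cite{MT2}.
\item Over number fields, Guillot, Min\'a\v{c}, Topaz and Wittenberg \cite{GMT} treat $n=4$, $p=2$, and Harpaz and Wittenberg \cite{HaW} treat all $n$ and $p$.
\item Over arbitrary fields and for $p=2$, Merkurjev and Scavia treat the degenerate products $\langle\chi_1,\chi_2,\chi_3,\chi_1\rangle$ in \cite{MS1}, and all fourfold products in \cite{MS2}. The latter proof relies on residues and specialization over rational function fields, and on Albert forms.
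\item For groups satisfying formal Hilbert 90, they prove in \cite{MS3} the vanishing of triple products for all $p$, and of the degenerate fourfold products for $p=2$. As far as we know, this was the best result on the question.
\end{enumerate}

One step of our proof has a parallel in \cite{Ma}. There a triple Massey product is represented by a bicyclic crossed product built from two elements with the same norm. Hilbert 90, applied to their quotient along the diagonal automorphism, breaks the algebra into two symbols. Our step is a property of a quadratic map $Q_c$ attached to a character $c$, so that it makes sense without a field. For $a,b,c,d\in H^1(G)$, let $Y_a$ and $Y_c$ be the two-element $G$-sets defined by $a$ and $c$. In the notation of Section 3,
\begin{equation}\label{intro}
0\in\langle a,b,c,d\rangle\iff \N_c(\beta\delta)=0\ \text{ in } H^2(Y_a)
\end{equation}
for some $\beta\in H^1(Y_a\times Y_c)$ and $\delta\in H^1(Y_c)$ of norms $b$ and $d$. The map $Q_c$ lets us write $\N_c(\beta\delta)$ as a sum of two cup products, but only over $Y_a$. The new point is an exchange formula between $Q_a$ and $Q_c$. It shows that after normalizing $\beta$ by means of $Q_a$, the decomposition given by $Q_c$ descends to $G$. The plan of correcting $\beta$ first and $\delta$ afterwards is borrowed from \cite{MS2}.

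Section 2 recalls Massey products and formal Hilbert 90. In Section 3 we review double covers of $G$-sets, construct $Q_c$, and prove the exchange formula. Section 4 establishes (\ref{intro}). In Section 5 we prove a descent statement for a factor of a cup product. Section 6 contains the main Theorem, its consequences, and an example showing that index $4$ is needed.

\section{$n$-fold Massey products}

This section fixes the definitions and isolates the part of Hilbert 90 that we use.

\subsection{Background}

Let $\chi_1,\dots,\chi_n\in H^1(G)=\Hom(G,\F)$. A \emph{defining system} is a family of continuous $1$-cochains $c_{i,j}$, for $1\leq i<j\leq n+1$ and $(i,j)\neq(1,n+1)$, with
$$c_{i,i+1}=\chi_i,\qquad \partial c_{i,j}=\sum_{i<k<j}c_{i,k}\,c_{k,j}.$$
The set $\langle\chi_1,\dots,\chi_n\rangle$ consists of the classes of the cocycles $\sum_{k=2}^{n}c_{1,k}\,c_{k,n+1}$, taken over all defining systems.

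Let $\U_m$ be the group of upper unitriangular $m\times m$ matrices over $\F$, and let $\bar\U_m$ be its quotient obtained by forgetting the $(1,m)$-entry. The \emph{superdiagonal} of a homomorphism to either group is the list of its $(i,i+1)$-entries. All homomorphisms are continuous.

\begin{thm}[{\cite[Theorem 2.4]{Dw}; see \cite{Ef} for profinite groups}]\label{Dwyer}
The product $\langle\chi_1,\dots,\chi_n\rangle$ is defined if and only if some homomorphism $G\to\bar\U_{n+1}$ has superdiagonal $(\chi_1,\dots,\chi_n)$. It vanishes if and only if some homomorphism $G\to\U_{n+1}$ has this superdiagonal.
\end{thm}

\subsection{Formal Hilbert 90}

\begin{defn}[\cite{DF}, \cite{MS3}]
Let $\theta\colon G\to\Z_2^\times$ be a homomorphism, and let $\Z/2^n\Z(1)$ be $\Z/2^n\Z$ with $G$ acting through $\theta$. The pair $(G,\theta)$ satisfies \emph{formal Hilbert 90} if $H^1(H,\Z/2^n\Z(1))\to H^1(H)$ is onto for all $n\geq1$ and all open subgroups $H$.
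\end{defn}

For $\e\in H^1(G)$, let $\Z/4\Z(\e)$ be $\Z/4\Z$ with $g$ acting by $(-1)^{\e(g)}$.

\begin{lem}\label{Bock}
The connecting map $H^1(G)\to H^2(G)$ of the sequence $0\to\F\to\Z/4\Z(\e)\to\F\to0$ is $\chi\mapsto\chi^2+\e\chi$.
\end{lem}

\begin{proof}
Lift $\chi$ to a function $\tilde\chi$ with values in $\{0,1\}\subset\Z/4\Z$. Then
$$(-1)^{\e(g)}\tilde\chi(h)-\tilde\chi(gh)+\tilde\chi(g)=2\big(\chi(g)\chi(h)+\e(g)\chi(h)\big).\qedhere$$
\end{proof}

\begin{defn}
The pair $(G,\e)$ satisfies \emph{condition $(S_m)$} if $\chi^2=\e\chi$ in $H^2(H)$ for every open subgroup $H$ of index dividing $m$ and every $\chi\in H^1(H)$.
\end{defn}

By Lemma \ref{Bock}, this says that $H^1(H,\Z/4\Z(\e))\to H^1(H)$ is onto for those $H$. Hence we have:

\begin{prop}\label{H90}
Suppose that $(G,\theta)$ satisfies formal Hilbert 90, and define $\e$ by $\theta\equiv(-1)^\e\pmod 4$. Then $(G,\e)$ satisfies $(S_m)$ for all $m$.
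\end{prop}

\section{Double covers}

Here we collect the standard facts on double covers, and then construct and study the map $Q_c$. We work with $G$-sets rather than subgroups so that trivial or linearly dependent characters need no separate treatment.

\subsection{Background}

Let $X$ be a finite discrete $G$-set. We regard $\F[X]$ as the ring of functions $X\to\F$ and put $H^i(X)=H^i(G,\F[X])$. For a point this is $H^i(G)$. A class $u\in H^i(X)$ has a \emph{component} $u_x\in H^i(G_x)$ at each $x\in X$, obtained by restricting to the stabilizer and evaluating at $x$. By Shapiro's lemma, the components at a set of orbit representatives give a ring isomorphism $H^*(X)\cong\prod_x H^*(G_x)$.

A map $f\colon Y\to X$ induces a pullback $f^*$, which we usually omit from the notation, and a map $f_*$ given by summing over fibers. The map $f_*$ commutes with base change and satisfies $f_*(\xi t)=f_*(\xi)t$ for $t\in H^*(X)$.

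We call $f$ a \emph{double cover} if all its fibers have two elements. It then has an involution $\s$ and a \emph{class} $c\in H^1(X)$, where $c_x$ is the character by which $G_x$ permutes $f^{-1}(x)$. Every element of $H^1(X)$ is the class of a double cover. We have $f^*f_*=1+\s$. The sequence $0\to\F[X]\to\F[Y]\to\F[X]\to0$ gives the exact sequence
\begin{equation}\label{Gysin}
H^i(X)\xrightarrow{f^*}H^i(Y)\xrightarrow{f_*}H^i(X)\xrightarrow{\ c\ }H^{i+1}(X)\xrightarrow{f^*}H^{i+1}(Y).
\end{equation}

We also need the degree one case of the multiplicative transfer of Evens \cite{Ev}, a map $\Nm\colon H^1(Y)\to H^2(X)$. Suppose first that $X$ is a point. A cocycle representing $\xi\in H^1(Y)$, together with the action on $Y$, is a homomorphism from $G$ to $\F[Y]\rtimes\Z/2\Z$. This is the group of signed $2\times2$ permutation matrices. Let $\Nm(\xi)$ be the second Stiefel--Whitney class of the resulting real representation of $G$. Changing the cocycle only conjugates the representation. For general $X$, define $\Nm(\xi)_x$ by applying this construction to $G_x$ and $f^{-1}(x)$. The map $\Nm$ commutes with base change along $X'\to X$ and with pullback along homomorphisms $G'\to G$.

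The identities we need for $\Nm$ are classical (compare \cite{Ev}, \cite{FM}). We prove them by means of the next lemma.

\begin{lem}\label{detect}
Let $K$ be a finite group, let $P$ be a free $\F[K]$-module of finite rank, and let $\Gamma=P\rtimes K$. A class in $H^2(\Gamma)$ that restricts to zero on both $P$ and $K$ is zero.
\end{lem}

\begin{proof}
The $K$-module $H^1(P)=\Hom(P,\F)$ is free, so $E_2^{1,1}=0$ in the Hochschild--Serre spectral sequence. Hence a class that restricts to zero on $P$ is inflated from $K$. Such a class is determined by its restriction to the subgroup $K$.
\end{proof}

\begin{prop}\label{norm}
Let $f\colon Y\to X$ be a double cover with class $c$.
\begin{enumerate}
\item $\Nm(f^*t)=t^2+ct$ for $t\in H^1(X)$.
\item If $X$ is a point and $G$ acts trivially on $Y=\{0,1\}$, then $\Nm(\xi)=\xi_0\xi_1$.
\item $\Nm(\xi+\eta)=\Nm(\xi)+\Nm(\eta)+f_*(\xi\cdot\s\eta)$ for $\xi,\eta\in H^1(Y)$.
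\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $X$ is a point. In (1) the representation is the sum of the sign characters $t$ and $t+c$. In (2) it is the sum of $\xi_0$ and $\xi_1$.

For (3), naturality reduces us to $G=(\F[Y]\oplus\F[Y])\rtimes\Z/2\Z$ with the two tautological classes $\xi,\eta$. We apply Lemma \ref{detect}. On $\Z/2\Z$ both classes are zero, and so are all the terms. On $\F[Y]\oplus\F[Y]$, by (2), the claim reads
$$(\xi_0+\eta_0)(\xi_1+\eta_1)=\xi_0\xi_1+\eta_0\eta_1+(\xi_0\eta_1+\xi_1\eta_0).\qedhere$$
\end{proof}

For $c\in H^1(G)$, let $Y_c$ be the two-element $G$-set with class $c$. For any $X$ we write $\N_c$, $\Nm_c$ and $\s_c$ for the maps $f_*$, $\Nm$ and $\s$ of the double cover $X\times Y_c\to X$. Given $a,c\in H^1(G)$, we put
$$E=Y_a\times Y_c,\qquad \N=\N_a\N_c=\N_c\N_a\colon H^*(E)\to H^*(G).$$
Thus $\N_c$ and $\Nm_c$ take $H^1(E)$ to the cohomology of $Y_a$, while $\N_a$ and $\Nm_a$ take it to the cohomology of $Y_c$.

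\begin{prop}\label{square}
For every $\eta\in H^1(E)$,
$$\N_a\Nm_c(\eta)+\Nm_a(\N_c\eta)=\N_c\Nm_a(\eta)+\Nm_c(\N_a\eta).$$
\end{prop}

\begin{proof}
By naturality we may take $G=\F[E]\rtimes(\Z/2\Z)^2$, where $(\Z/2\Z)^2$ acts simply transitively on $E$, and $\eta$ is the tautological class. We use Lemma \ref{detect} again. On $(\Z/2\Z)^2$ the class $\eta$ is zero, and so are both sides. The subgroup $\F[E]$ acts trivially on $E$, so there $\eta$ has four components $\eta_{ij}$, with $i\in Y_a$ and $j\in Y_c$. The left side becomes
$$\eta_{00}\eta_{01}+\eta_{10}\eta_{11}+(\eta_{00}+\eta_{01})(\eta_{10}+\eta_{11}).$$
This is the second elementary symmetric function of the $\eta_{ij}$. By symmetry the right side is the same.
\end{proof}

\subsection{Construction of a quadratic map $Q_c$}

For the rest of this section assume that $(G,\e)$ satisfies $(S_4)$. Call a finite $G$-set \emph{small} if the size of each orbit divides $4$. Then
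\begin{equation}\label{sq}
t^2=\e t\qquad\text{for all small $X$ and all } t\in H^1(X).
\end{equation}

Let $c\in H^1(G)$. Since $c(c+\e)=0$, the sequence (\ref{Gysin}) provides a class $r_c\in H^1(Y_c)$ with $\N_c(r_c)=c+\e$. We fix one. For any finite $G$-set $X$, define
$$Q_c\colon H^1(X\times Y_c)\to H^2(X),\qquad Q_c(\xi)=\Nm_c(\xi)+\N_c(r_c\,\xi).$$
This map commutes with base change along $X'\to X$.

\begin{prop}\label{Q}
Let $\xi,\eta\in H^1(X\times Y_c)$.
\begin{enumerate}
\item $Q_c(\xi+\eta)=Q_c(\xi)+Q_c(\eta)+\N_c(\xi\cdot\s_c\eta)$.
\item If $X$ is small and $t\in H^1(X)$, then $Q_c(t)=0$ and
$$Q_c(\xi+t)=Q_c(\xi)+\N_c(\xi)\,t.$$
\item If $X$ has at most two elements, then $Q_c(\xi)\in\N_c(\xi)\cdot H^1(X)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) This follows from Proposition \ref{norm}(3), as the second summand of $Q_c$ is additive.

(2) By Proposition \ref{norm}(1) and (\ref{sq}),
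$$Q_c(t)=t^2+ct+(c+\e)t=t^2+\e t=0.$$
The second formula now follows from (1).

(3) Let $X'\to X$ be the double cover with class $\N_c(\xi)$. It is small. The class $\N_c(\xi)$ becomes zero on $X'$. So by (\ref{Gysin}) for $X'\times Y_c\to X'$, the pullback of $\xi$ comes from some $t\in H^1(X')$. By (2), $Q_c(\xi)$ becomes zero on $X'$. Now apply (\ref{Gysin}) to $X'\to X$.
\end{proof}

\begin{rem}
By (1), $\N_c(\beta\delta)=Q_c(\beta+\s_c\delta)+Q_c(\beta)+Q_c(\s_c\delta)$, and (3) applies to each of the three terms. This resembles the decomposition in \cite[Section 3]{Ma}. The class $\beta+\s_c\delta$ is analogous to the quotient of the two norm elements, and the cover $X'$ used for it to the fixed field of the diagonal automorphism. The definition of $Q_c$ was suggested by the relation between Stiefel--Whitney classes and trace forms \cite{Se}, which we do not use.
\end{rem}

We can now prove the exchange formula.

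\begin{thm}\label{exchange}
Let $a,c\in H^1(G)$ and $\eta\in H^1(E)$. Then
$$\N_aQ_c(\eta)+\N_cQ_a(\eta)=Q_a(\N_c\eta)+Q_c(\N_a\eta),$$
and this class lies in $\N(\eta)\cdot H^1(G)$.
\end{thm}

\begin{proof}
The projection formula gives
\begin{align*}
\N_aQ_c(\eta)&=\N_a\Nm_c(\eta)+\N(r_c\eta), & Q_c(\N_a\eta)&=\Nm_c(\N_a\eta)+\N(r_c\eta),\\
\N_cQ_a(\eta)&=\N_c\Nm_a(\eta)+\N(r_a\eta), & Q_a(\N_c\eta)&=\Nm_a(\N_c\eta)+\N(r_a\eta).
\end{align*}
The sum of the four right-hand sides is zero by Proposition \ref{square}, which proves the identity. Both $Q_a(\N_c\eta)$ and $Q_c(\N_a\eta)$ lie in $\N(\eta)\cdot H^1(G)$, by Proposition \ref{Q}(3) with $X$ a point.
\end{proof}

\section{Fourfold Massey products and double covers}

We now express fourfold Massey products through the cohomology of $E=Y_a\times Y_c$. No hypothesis on $G$ is needed here. Reductions of this kind to cup products go back to \cite{GMT} and \cite{GM}.

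\begin{prop}\label{translate}
Let $a,b,c,d\in H^1(G)$. Consider the pairs $\beta\in H^1(E)$, $\delta\in H^1(Y_c)$ with $\N(\beta)=b$ and $\N_c(\delta)=d$.
\begin{enumerate}
\item $\langle a,b,c,d\rangle$ is defined if and only if $\N(\beta\delta)=0$ in $H^2(G)$ for some such pair.
\item $\langle a,b,c,d\rangle$ vanishes if and only if $\N_c(\beta\delta)=0$ in $H^2(Y_a)$ for some such pair.
\end{enumerate}
\end{prop}

\begin{proof}
Give $\F[Y_a]$ the basis $e_1,e_2$, where $e_1$ is the sum of the two points and $e_2$ is one of them. Then $g\in G$ acts by
$A(g)=\left(\begin{smallmatrix}1&a(g)\\0&1\end{smallmatrix}\right)$,
and the $e_2$-coordinate is the map $\N_a$. In the same way, give $\F[Y_c]$ a basis $e_3,e_4$, in which $g$ acts by a matrix $C(g)$.

A continuous map $\rho\colon G\to\U_5$ with $(1,2)$-entry $a$ and $(3,4)$-entry $c$ can be written uniquely in the block form
$$\rho(g)=\begin{pmatrix}A(g)&B(g)C(g)&Z(g)\\0&C(g)&D(g)\\0&0&1\end{pmatrix},$$
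where $B(g)\in\Hom(\F[Y_c],\F[Y_a])$, $D(g)\in\F[Y_c]$ and $Z(g)\in\F[Y_a]$. Multiplying out, $\rho$ is a homomorphism exactly when $B$ and $D$ are cocycles and
\begin{equation}\label{Z}
\partial Z(g,h)=B(g)\big(g\cdot D(h)\big).
\end{equation}
For homomorphisms to $\bar\U_5$ the conditions are the same, except that $Z$ and (\ref{Z}) are read modulo $e_1$.

Identify $\Hom(\F[Y_c],\F[Y_a])$ with $\F[E]$ by taking matrix entries with respect to the points of $Y_a$ and $Y_c$. Let $\beta$ and $\delta$ be the classes of $B$ and $D$. The $(2,3)$-entry of $\rho(g)$ is the $e_2$-coordinate of $B(g)e_3$, which is the sum $\N(B(g))$ of all the entries of $B(g)$. The $(4,5)$-entry is $\N_c(D(g))$. The right side of (\ref{Z}) is a cocycle representing $\N_c(\beta\delta)$, and its reduction modulo $e_1$ represents $\N(\beta\delta)$. Both statements now follow from Theorem \ref{Dwyer}.
\end{proof}

\begin{rem}\label{middle}
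In this proof any cocycles representing $\beta$ and $\delta$ may be used. The $(2,4)$-entry of $\rho$ depends only on $c$ and the cocycle $\N_a(B)$. So it is unchanged when a cocycle pulled back from $Y_c$ is added to $B$.
\end{rem}

\section{Descent of a factor}

Proposition \ref{Q} produces cup products whose factors live on $Y_a$. The goal of this section is a criterion for replacing one factor by a class from $G$. For fields, the criterion appears in \cite{MS2}, where it is proved with Albert forms. We derive it from $(S_4)$ by comparing connecting maps for three lattices attached to a square. Permutation lattices of dihedral groups were used for related purposes by Positselski \cite{Po}.

Assume that $(G,\e)$ satisfies $(S_4)$. Fix $a\in H^1(G)$ and $\pi\in H^1(Y_a)$, and let $X\to Y_a$ be the double cover with class $\pi$. View $X$ as the set of vertices of a square whose diagonals are the two fibers, and write $\bar x$ for the vertex opposite to $x$. Then $G$ acts on the square. Let $X'$ be the set of its four sides, which is a small $G$-set.

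For adjacent vertices $x,x'$, the element $\omega=(x+\bar x)-(x'+\bar x')$ of $\Z[X]$ is preserved by $G$ up to sign. We define two $G$-lattices
$$L=\Z[X]/\Z\omega,\qquad \Lambda=\Z[X]/\langle x+\bar x,\ x'+\bar x'\rangle$$
and two $G$-maps
$$\Lambda\xleftarrow{\ p\ }L\xrightarrow{\ \iota\ }\Z[X'].$$
Here $p$ is the projection, and $\iota$ sends a vertex to the sum of the two sides containing it. Note that $\iota(\omega)=0$.

Put $V=L/2L$, which is $\F[X]$ modulo the sum of all the vertices. We have $\Lambda/2\Lambda=\F[Y_a]$. Reducing $p$ and $\iota$ modulo $2$ gives exact sequences
\begin{gather}
0\to\F\to V\xrightarrow{\ p\ }\F[Y_a]\to0,\label{seqp}\\
0\to V\xrightarrow{\ \iota\ }\F[X']\to\F\to0,\label{seqi}
\end{gather}
where the last map in (\ref{seqi}) is the sum of the coefficients.

\begin{lem}\label{connect}
\begin{enumerate}
\item The connecting map $H^1(Y_a)\to H^2(G)$ of (\ref{seqp}) is $\mu\mapsto\N_a(\pi\mu)$.
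\item Let $\partial\colon H^1(G)\to H^2(G,V)$ be the connecting map of (\ref{seqi}). Then $p\,\partial(t)=(\s_a\pi)\,t$ in $H^2(Y_a)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The sequence (\ref{seqp}) is the pushout of $0\to\F[Y_a]\to\F[X]\to\F[Y_a]\to0$ along $\N_a\colon\F[Y_a]\to\F$. The connecting map of the latter sequence is multiplication by $\pi$.

(2) We have $p\,\partial(t)=\kappa t$, where $\kappa\in H^1(Y_a)$ is the image under $p$ of the extension class of (\ref{seqi}). Choose a side $s=\{x,x'\}$, and let $y,y'\in Y_a$ be the images of $x,x'$. Then $\kappa$ is represented by $g\mapsto p(v_g)$, where $\iota(v_g)=gs+s$.

Let $g$ fix $y$, and hence $y'$. There are four cases.
\begin{itemize}
\item If $g$ fixes $x$ and $x'$, then $v_g=0$.
\item If $g$ moves only $x$, then $v_g=x'$ and $p(v_g)=y'$.
\item If $g$ moves only $x'$, then $v_g=x$ and $p(v_g)=y$.
\item If $g$ moves both, then $v_g=x+\bar x'$ and $p(v_g)=y+y'$.
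\end{itemize}
So the $y$-coordinate of $p(v_g)$ is $1$ exactly when $g$ moves $x'$. That is, $\kappa_y=\pi_{y'}$. Likewise $\kappa_{y'}=\pi_y$, and so $\kappa=\s_a\pi$.
\end{proof}

For a $G$-lattice $M$, let
$$\mathfrak b_M\colon H^1(G,M/2M)\to H^2(G,M/2M)$$
be the connecting map of $0\to M/2M\to M\otimes\Z/4\Z(\e)\to M/2M\to0$. It is natural in $M$.

\begin{lem}\label{bM}
We have $\mathfrak b_{\Z[X']}=0$, and $\mathfrak b_\Lambda(\mu)=\pi\mu$ for all $\mu\in H^1(Y_a)$.
\end{lem}

\begin{proof}
Both maps can be computed componentwise by Lemma \ref{Bock}. The first is $t\mapsto t^2+\e t$, which is zero by (\ref{sq}). The lattice $\Lambda$ is a sum of two copies of $\Z$ indexed by $y\in Y_a$, and $G_y$ acts on its copy by the sign character $\pi_y$. Hence $\mathfrak b_\Lambda(\mu)=\mu^2+(\e+\pi)\mu=\pi\mu$.
\end{proof}

\begin{prop}\label{descent}
Let $\pi,\mu\in H^1(Y_a)$. If $\N_a(\pi\mu)\in\N_a(\pi)\cdot H^1(G)$, then $\pi\mu=\pi t$ for some $t\in H^1(G)$.
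\end{prop}

\begin{proof}
Write $\N_a(\pi\mu)=\N_a(\pi)t_0$ with $t_0\in H^1(G)$. Replacing $\mu$ by $\mu+t_0$, we may assume that $\N_a(\pi\mu)=0$.

By Lemma \ref{connect}(1), $\mu=p(v)$ for some $v\in H^1(G,V)$. By Lemma \ref{bM},
$$\iota\,\mathfrak b_L(v)=\mathfrak b_{\Z[X']}(\iota v)=0.$$
So (\ref{seqi}) gives $t\in H^1(G)$ with $\mathfrak b_L(v)=\partial(t)$. Applying $p$, and using Lemmas \ref{bM} and \ref{connect}(2), we get
$$\pi\mu=\mathfrak b_\Lambda(pv)=p\,\mathfrak b_L(v)=(\s_a\pi)\,t.$$
Applying $\N_a$ shows that $\N_a(\pi)\,t=0$. Since $\s_a\pi=\pi+\N_a(\pi)$, we conclude that $\pi\mu=\pi t$.
\end{proof}

\section{Proof of the main Theorem}

In this section we combine the exchange formula with the descent criterion. We keep the assumption that $(G,\e)$ satisfies $(S_4)$, fix $a,c\in H^1(G)$, and begin with the correction of $\beta$.

\begin{prop}\label{correct}
Let $\beta\in H^1(E)$ and $\delta\in H^1(Y_c)$, and put $d=\N_c(\delta)$. There is $\varphi\in H^1(Y_c)$ such that $\beta'=\beta+\varphi$ satisfies
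$$\N_c(\beta'\delta)\in\N_c(\beta')\cdot H^1(Y_a)+d\cdot H^1(G).$$
\end{prop}

\begin{proof}
We apply Proposition \ref{Q} to $Q_a$, with $X=Y_c$. By part (3),
$$Q_a(\beta+\s_c\delta)=\N_a(\beta+\s_c\delta)\,\varphi$$
for some $\varphi\in H^1(Y_c)$. Put
$$\beta'=\beta+\varphi,\qquad \eta=\beta'+\s_c\delta,\qquad \alpha=\N_c(\beta')\in H^1(Y_a).$$
By part (2), $Q_a(\eta)=0$.

Next we apply Proposition \ref{Q} to $Q_c$, with $X=Y_a$. As $\N_c(\eta)=\alpha+d$, part (3) gives $Q_c(\eta)=(\alpha+d)\mu$ for some $\mu\in H^1(Y_a)$. Since $Q_a(\eta)=0$, Theorem \ref{exchange} shows that
$$\N_a\big((\alpha+d)\mu\big)=\N_aQ_c(\eta)\in\N(\eta)\cdot H^1(G)=\N_a(\alpha+d)\cdot H^1(G).$$
By Proposition \ref{descent} with $\pi=\alpha+d$, there is $h\in H^1(G)$ with
$$Q_c(\eta)=(\alpha+d)h.$$

Part (3) also gives $Q_c(\beta')=\alpha\mu_1$ with $\mu_1\in H^1(Y_a)$. The class $\s_c\delta$ comes from $Y_c$, so part (3) with $X$ a point, followed by base change to $Y_a$, gives $Q_c(\s_c\delta)=dh_1$ with $h_1\in H^1(G)$. Finally, by part (1),
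$$\N_c(\beta'\delta)=Q_c(\eta)+Q_c(\beta')+Q_c(\s_c\delta)=\alpha(h+\mu_1)+d(h+h_1).\qedhere$$
\end{proof}

\begin{thm}\label{Main}
Let $G$ be a profinite group, and suppose that $(G,\e)$ satisfies $(S_4)$ for some $\e\in H^1(G)$. Then every defined fourfold Massey product of classes in $H^1(G)$ vanishes.

More precisely, for every homomorphism $G\to\bar\U_5$ there is a homomorphism $G\to\U_5$ with the same superdiagonal and the same $(2,4)$-entry.
\end{thm}

\begin{proof}
Let $G\to\bar\U_5$ have superdiagonal $(a,b,c,d)$. As in Proposition \ref{translate}, it gives classes $\beta\in H^1(E)$ and $\delta\in H^1(Y_c)$ with
$$\N(\beta)=b,\qquad\N_c(\delta)=d,\qquad\N(\beta\delta)=0.$$
The map $\N_a$ kills every class pulled back from $Y_c$. So these equations still hold after we replace $\beta$ by the class $\beta'$ of Proposition \ref{correct}. Writing $\alpha=\N_c(\beta')$, we have
$$\N_c(\beta'\delta)=\alpha\mu+dk,\qquad\text{with }\mu\in H^1(Y_a),\ k\in H^1(G).$$
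Apply $\N_a$. As $\N(\beta'\delta)=0$ and $\N_a(dk)=0$, we find $\N_a(\alpha\mu)=0$. By Proposition \ref{descent}, $\alpha\mu=\alpha t$ for some $t\in H^1(G)$.

Now put $\beta''=\beta'+k$ and $\delta'=\delta+t$. These classes still have norms $b$ and $d$, and
$$\N_c(\beta''\delta')=\N_c(\beta'\delta)+\alpha t+kd+\N_c(kt)=(\alpha t+dk)+\alpha t+kd=0.$$
By Proposition \ref{translate}(2), $\langle a,b,c,d\rangle$ vanishes. The class $\beta''-\beta=\varphi+k$ is pulled back from $Y_c$, so the assertion on the $(2,4)$-entry follows from Remark \ref{middle}.
\end{proof}

Together with Proposition \ref{H90}, this answers the question of Merkurjev and Scavia for $n=4$ and $p=2$.

\begin{cor}\label{answer}
If $(G,\theta)$ satisfies formal Hilbert 90 at the prime $2$, then every defined fourfold Massey product of classes in $H^1(G,\F)$ vanishes.
\end{cor}

For absolute Galois groups we recover the theorem of \cite{MS2}, which was not used above. The same conclusion now holds for many schemes.

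\begin{cor}
Let $T$ be a connected scheme on which $2$ is invertible. Suppose that $\Pic(T')[2]\subseteq2\Pic(T')$ for every connected finite \'etale cover $T'\to T$ of degree dividing $4$. Then defined fourfold Massey products in the mod $2$ cohomology of $\pi_1^{\text{\rm\'et}}(T)$ vanish. This applies whenever $T$ is the spectrum of a connected semilocal $\Z[1/2]$-algebra.
\end{cor}

\begin{proof}
Define $\e$ by $\mu_4\cong\Z/4\Z(\e)$. For $n=2,4$, Kummer theory gives exact sequences
$$0\to\mathcal O(T')^\times/n\to H^1(\pi_1^{\text{\rm\'et}}(T'),\mu_n)\to\Pic(T')[n]\to0.$$
The squaring map $\mu_4\to\mu_2$ induces the natural surjection on the left terms. On the right terms it induces multiplication by $2$, which is onto by assumption. So $(S_4)$ holds. A finite cover of a semilocal ring is semilocal, and therefore has trivial Picard group.
\end{proof}

Theorem \ref{Main} also restricts presentations. Let $S$ be the free pro-$2$ group on $x_1,\dots,x_m$, embedded in $\F\langle\!\langle X_1,\dots,X_m\rangle\!\rangle^\times$ by $x_i\mapsto1+X_i$. Let $S_{(n)}$ be the subgroup of those $g$ for which $g-1$ has no terms of degree less than $n$. This is the Zassenhaus filtration.

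\begin{cor}\label{present}
Let $R$ be a closed normal subgroup of $S$ with $R\subseteq S_{(4)}$ and $R\not\subseteq S_{(5)}$. Then $G=S/R$ has a defined fourfold Massey product that does not vanish. Hence $(G,\e)$ fails $(S_4)$ for every $\e$, and $G$ does not satisfy formal Hilbert 90 for any $\theta$.
\end{cor}

\begin{proof}
Choose $r\in R$ and a monomial $X_iX_jX_kX_l$ that occurs in $r$. Let $\chi_1,\dots,\chi_m$ be the basis of $H^1(G)=H^1(S)$ dual to the generators. Since $S$ is free, there are homomorphisms $\rho\colon S\to\U_5$ with superdiagonal $(\chi_i,\chi_j,\chi_k,\chi_l)$.

For any such $\rho$ and any $g\in S_{(4)}$, the matrix $\rho(g)-1$ is zero outside the $(1,5)$-entry, and that entry is the coefficient of $X_iX_jX_kX_l$ in $g$. So $\rho$ induces a homomorphism $G\to\bar\U_5$, but $\rho(r)\neq1$. By Theorem \ref{Dwyer}, $\langle\chi_i,\chi_j,\chi_k,\chi_l\rangle$ is defined and does not vanish.
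\end{proof}

We end by showing that the hypothesis of Theorem \ref{Main} cannot be weakened to $(S_2)$.

\begin{prop}
Let $G$ be the pro-$2$ group with generators $x_1,\dots,x_4$ and the single relation $r=[[x_1,x_2],[x_3,x_4]]$. Then $(G,0)$ satisfies $(S_2)$, and $G$ has a defined fourfold Massey product that does not vanish.
\end{prop}

\begin{proof}
Write $G=S/R$. Let $H$ be a subgroup of index at most $2$ in $G$, and let $\tilde H$ be its preimage in $S$. Then $\tilde H$ contains $[S,S]$, so $R\subseteq[\tilde H,\tilde H]$. As $\tilde H$ is a free pro-$2$ group, $H^{\rm ab}=\tilde H^{\rm ab}$ is a free $\Z_2$-module. Thus every character $H\to\F$ lifts to $\Z/4\Z$, and $(S_2)$ holds.

The lowest term of $r-1$ is the Lie element $[[X_1,X_2],[X_3,X_4]]$, which has degree $4$ and contains $X_1X_2X_3X_4$. So Corollary \ref{present} applies.
\end{proof}

\end{document}
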